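\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divs}{div}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}

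\title[Intersections of a quadric and a cubic]{Decompositions of the diagonal of intersections of a quadric and a cubic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a very general complex intersection of a quadric and a cubic of dimension five, six or seven admits no decomposition of the diagonal. This completes the solution of the stable rationality problem for very general complete intersections of dimension at most six, apart from cubic hypersurfaces. The method also applies to cubic fibrations over the line up to dimension seven, and to varieties of lines on cubics up to dimension nine. Our obstruction takes values in a quotient of the Chow group of zero-cycles of a cubic threefold.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. It is \emph{rational} if it is birational to $\PP^n$, and \emph{stably rational} if its product with some projective space is rational. It is \emph{retract rational} if the identity of a dense open subset factors through an open subset of a projective space. It admits a \emph{decomposition of the diagonal} if
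$$
[\Delta_X]=[X\times p]+Z\quad\text{in }\CH_n(X\times X)
$$
for a point $p$ and a cycle $Z$ whose support does not dominate the first factor. One has
$$
\text{rational}\ \Rightarrow\ \text{stably rational}\ \Rightarrow\ \text{retract rational}\ \Rightarrow\ \text{decomposition of the diagonal}.
$$

We ask which very general complete intersections have these properties. The main tool is the specialization method of Voisin \cite{Voi15} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, which Lange and Schreieder \cite{LS} extended to affine families. Lange and Zhang \cite{LZ} used it to give logarithmic degree bounds for complete intersections. Hotchkiss \cite{Hot} then treated hypersurfaces of degree at least five in all dimensions, and B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} treated quartics. By Liang and Xu \cite[Corollary~1.10]{LX}, one equation of degree at least four rules out a decomposition of the diagonal in any codimension and characteristic.

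These theorems do not reach equations of degrees two and three. The very general cubic threefold was settled by Engel, de Gaay Fortman and Schreieder \cite{EGFS}, and cubics of larger dimension remain open. The multidegree closest to the cubic is $(2,3)$. Here Hassett and Tschinkel \cite{HT} treated threefolds. For fourfolds, Nicaise and Ottem \cite[Theorem~7.1]{NO} proved stable irrationality, and Skauli \cite{Ska} excluded a decomposition of the diagonal. Fiammengo and L\"uders \cite{FL25} related the problem in dimension $n$ to cubics of dimension $n-1$, and so recovered the fourfold case from \cite{EGFS}. Ottem \cite{Ott} reached dimension six for the multidegrees $(2,2,3)$ and $(2,2,2,2)$. To our knowledge, the multidegree $(2,3)$ was open in every dimension greater than four.

Our main result goes four dimensions beyond the cubic threefold.

\begin{theorem}\label{thm:main}
Let $4\leq n\leq7$. A very general intersection of a quadric and a cubic in $\PP^{n+2}_\CC$ admits no decomposition of the diagonal. The same holds for every very general complete intersection of dimension $n$ with equations of degrees at least two, other than a cubic hypersurface or an intersection of quadrics. These varieties are neither stably rational nor retract rational.
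\end{theorem}

Together with known results on intersections of quadrics, this gives a classification in dimensions five and six. For dimension four, see \cite[Section~7]{NO}.

\begin{corollary}\label{cor:classification}
Let $X$ be a very general complex complete intersection of dimension five or six with equations of degrees at least two. Suppose that $X$ is not a cubic hypersurface. The following are equivalent:
\begin{itemize}
\item $X$ is rational.
\item $X$ is stably rational.
\item $X$ is an intersection of at most three quadrics.
\end{itemize}
\end{corollary}

The next theorem concerns products of projective spaces.

\begin{theorem}\label{thm:products}
Let $a\geq1$ and $b\geq4$. Let $X\subset\PP^a_\CC\times\PP^b_\CC$ be a very general complete intersection of ample hypersurfaces, one of which has bidegree at least $(2,3)$. If $4\leq\dim X\leq7$, then $X$ admits no decomposition of the diagonal.
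\end{theorem}

For hypersurfaces of bidegree $(d,3)$ in $\PP^1\times\PP^b$, the bound of \cite[Theorem~1.8]{LX} is $b\leq4$. Theorem~\ref{thm:products} raises it to $b\leq7$. It also decides all the entries of bidegree $(d,3)$ left open in \cite[Table~2]{FL26}.

A cubic with one node is determined by an intersection of a quadric and a cubic. This leads to the following consequence.

\begin{corollary}\label{cor:lines}
For $6\leq n\leq9$, the variety of lines on a very general complex cubic $n$-fold admits no decomposition of the diagonal.
\end{corollary}

We do not settle cubics of dimension at least four, or the multidegree $(2,3)$ in dimension at least eight. Our proofs depend on the theorem of \cite{EGFS}.

All these results come from one reference variety. It is birational to a quadric bundle over $\PP^4$ of the shape introduced by Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. Ottem \cite{Ott} used such a bundle over $\PP^3$ for quartic sixfolds. In our case the usual symbol is ramified, so we evaluate zero-cycles in a different group:
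$$
\CH_0(V_\kappa)\big/\bigl(2\CH_0(V_\kappa)+\pi_*\CH_0(\cC_\kappa)\bigr).
$$
Here $V$ is a very general cubic threefold, $\kappa=\CC(V)$, and $\pi:\cC\to V$ is an explicit conic bundle. The central point is that the generic point of $V$ is nonzero in this group. Otherwise the identity of $H^3(V,\ZZ)$ would be, modulo two, a sum of two correspondences. One is supported on a divisor, and is even by \cite{EGFS} and \cite{Voi17}. The other passes through $\cC$. We show that it is even by a separate specialization, to a cubic with Eckardt points.

Taking the obstruction in zero-cycles on a stratum of a degeneration is an idea of Pavic--Schreieder \cite{PS} and Lange--Schreieder \cite{LS}. Checking an evaluation map on an affine variety by valuations and reciprocity on curves follows the pattern of \cite[Section~3]{LX}.

Section~\ref{sec:specialization} collects the specialization statements. Section~\ref{sec:cubic} studies the conic bundle over the cubic threefold. Section~\ref{sec:reference} constructs the reference varieties and their evaluation map. Section~\ref{sec:proofs} proves the results above.

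\section*{AI disclosure}
The arguments and the text of this paper were produced by an AI system.

\section{Generic-point classes and specialization}\label{sec:specialization}

For an integral variety $U$ over a field $k$, let $\delta_U\in\CH_0(U_{k(U)})$ be the class of the diagonal point. This class is compatible with restriction to dense open subsets. A smooth complex projective variety $X$ admits a decomposition of the diagonal exactly when $\delta_X$ is the class of a complex point.

We use the following case of \cite[Corollary~2.10]{LX}, which rests on \cite[Lemma~3.8]{LS}.

\begin{proposition}\label{prop:transfer}
Let $X\subset\prod_j\PP^{N_j}_\CC$ be a very general complete intersection of ample hypersurfaces, of dimension $n>0$. Let $\Omega$ be an algebraically closed field of characteristic zero. Let $W=\{g_1=\dots=g_r=0\}\subset\bA^{n+r}_\Omega$ be an integral scheme of dimension $n$ with $\delta_W\neq0$ modulo two.

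Suppose that the coordinates of $\bA^{n+r}$ can be divided into groups of sizes at most $N_j$, so that the multidegrees of $g_1,\dots,g_r$ are bounded by those of $r$ distinct equations of $X$. Then $X$ admits no decomposition of the diagonal.
\end{proposition}

The next standard lemma lets us test the generic-point class at a single point.

\begin{lemma}\label{lem:point}
Let $U$ be a geometrically integral variety over a field $K$ with $\delta_U=0$ modulo two. For every extension $L/K$ and every smooth point $P\in U(L)$, one has $[P]=0$ in $\CH_0(U_L)/2$.
\end{lemma}

\begin{proof}
The class $\delta_{U_L}$ vanishes modulo two by extension of scalars. A regular system of parameters of $\cO_{U_L,P}$ gives a chain of discrete valuation rings leading from $L(U)$ to $L$. The residue field of each ring is the fraction field of the next. The tautological point of $U$ is defined over each of these rings. The specialization maps of \cite[Section~20.3]{Ful} therefore carry $\delta_{U_L}$ to $[P]$.
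\end{proof}

\section{A conic bundle over a cubic threefold}\label{sec:cubic}

\subsection{Split points}
Fix coordinates $x_0,\dots,x_4$ on $\PP^4_\CC$. For a smooth cubic threefold $V\subset\PP^4$, let
$$
\cC_V=\{x_0a_0^2+x_1a_1^2+x_2a_2^2=0\}\subset V\times\PP^2_{[a_0:a_1:a_2]},
$$
and let $\pi:\cC_V\to V$ be the projection.

\begin{definition}\label{def:split}
Let $\kappa/\CC$ be a field extension. A point $x\in\PP^4(\kappa)$ is \emph{split} if the form $x_0a_0^2+x_1a_1^2+x_2a_2^2$ has a nontrivial zero over $\kappa$. Define
$$
A_V(\kappa)=\CH_0(V_\kappa)\big/\bigl(2\CH_0(V_\kappa)+\pi_*\CH_0((\cC_V)_\kappa)\bigr).
$$
For a finite extension $\kappa'/\kappa$ and $x\in V(\kappa')$, let $[x]\in A_V(\kappa)$ be the pushforward of $[\Spec\kappa']$.
\end{definition}

\begin{remark}\label{rmk:split}
We will use three elementary facts.
\begin{enumerate}
\item If $x\in V(\kappa')$ is split, then it lifts to $\cC_V$, so $[x]=0$.
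\item The reduction of a split point over a discretely valued field is split.
\item Every point with $x_0x_1x_2=0$ is split. At a nonsplit point $[1:x_1:\dots:x_4]$, the quaternion algebra $(-x_1,-x_2)$ is a division algebra. Its norm form $\langle1,x_1,x_2,x_1x_2\rangle$ is then anisotropic.
\end{enumerate}
\end{remark}

The goal of this section is the following strengthening of \cite[Corollary~1.4]{EGFS}.

\begin{theorem}\label{thm:cubic}
Let $V\subset\PP^4_\CC$ be a very general cubic threefold. Then the image of $\delta_V$ in $A_V(\CC(V))$ is nonzero.
\end{theorem}

A cycle $Z\in\CH_3(V\times V)$ acts on $H^3(V,\ZZ)$ and on $H^3(V,\ZZ/2)=H^3(V,\ZZ)/2$ by
$$
Z^*\alpha=p_{1*}([Z]\cup p_2^*\alpha).
$$
The monodromy group of cubic threefolds has finite index in the integral symplectic group \cite{Bea}. Hence, for very general $V$, every endomorphism of the Hodge structure $H^3(V,\ZZ)$ is multiplication by an integer. In that case we write $Z^*=m(Z)\id$.

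\subsection{Correspondences supported on a divisor}
We need two known theorems. A very general complex cubic threefold admits no decomposition of the diagonal \cite[Corollary~1.4]{EGFS}. A smooth complex cubic threefold admits such a decomposition as soon as it admits one in $H^6(V\times V,\ZZ)$ \cite[Theorem~1.1]{Voi17}. We combine them as in Voisin's study of the essential $\CH_0$-dimension in \cite{Voi17}.

\begin{lemma}\label{lem:divisor}
Let $V$ be very general. If the support of $Z\in\CH_3(V\times V)$ does not dominate the first factor, then $m(Z)$ is even.
\end{lemma}

\begin{proof}
The cubic $V$ has a unirational parametrization of degree two. Thus $2[\Delta_V]=2[V\times p]+Z_0$, where $Z_0$ does not dominate the first factor. In particular $m(Z_0)=2$. If $m(Z)$ is odd, we may add a multiple of $Z_0$ and assume that $m(Z)=1$.

The cohomology of $V$ is torsion-free and vanishes in degrees one and five. In even degrees it is generated by the classes of $V$, a hyperplane section $H$, a line $\ell$ and a point $p$. The class of $\Delta_V-Z$ has no K\"unneth component in $H^3\otimes H^3$. It is therefore an integral combination of the classes of
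$$
V\times p,\qquad H\times\ell,\qquad \ell\times H,\qquad p\times V.
$$
Comparing degrees over the first factor shows that $V\times p$ has coefficient one. The other three cycles do not dominate the first factor. So $V$ has a cohomological decomposition of the diagonal, contrary to the two theorems above.
\end{proof}

\subsection{Correspondences through the conic bundle}
We first work on one particular cubic. Let
$$
V_0=\{x_1(x_4^2-x_1^2)+g=0\},\qquad g=x_0x_3^2-x_2^3+x_0^2x_2.
$$
Its equation is a sum of two nonsingular forms in disjoint sets of variables, so $V_0$ is smooth.

\begin{lemma}\label{lem:eckardt}
There is a nonzero class $\varepsilon\in H^3(V_0,\ZZ/2)$ such that $((\id\times\pi)_*\Gamma)^*\varepsilon=0$ for every $\Gamma\in\CH_3(V_0\times\cC_{V_0})$.
\end{lemma}

\begin{proof}
All cohomology in this proof has coefficients in $\ZZ/2$.

\smallskip\noindent\emph{Step 1: construction of the class.}
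Let $E=\{g=0\}\subset\PP^2_{[x_0:x_2:x_3]}$. This is the elliptic curve $\eta^2=\xi^3-\xi$, where $\xi=x_2/x_0$ and $\eta=x_3/x_0$. The divisor of $\xi$ is $2(0,0)-2\infty$. Adjoining $\sqrt\xi$ thus gives a connected \'etale double cover of $E$. Let $0\neq\beta\in H^1(E)$ be its class.

The sections $S=V_0\cap\{x_1=0\}$ and $S'=V_0\cap\{x_1=x_4\}$ are cones over $E$. Their vertices are
$$
o=[0:0:0:0:1]\notin S',\qquad o'=[0:1:0:0:1]\notin S.
$$
They meet transversally along the copy of $E$ in the plane $x_1=x_4=0$. Let $V_1$ be the blow-up of $V_0$ at $o$ and $o'$. Pullback identifies $H^3(V_0)$ with $H^3(V_1)$. The strict transforms $i:S_1\hookrightarrow V_1$ and $i':S_1'\hookrightarrow V_1$ are $\PP^1$-bundles over $E$, with projections $\rho$ and $\rho'$. Define
$$
\varepsilon=i_*\rho^*\beta.
$$
Choose $\beta'\in H^1(E)$ with $\beta\cup\beta'\neq0$. The two ruled surfaces meet transversally along a common section, so
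$$
\int_{V_1}\varepsilon\cup i'_*\rho'^*\beta'=\int_E\beta\cup\beta'\neq0.
$$
Hence $\varepsilon\neq0$.

\smallskip\noindent\emph{Step 2: an equation for $S_1$ modulo squares.}
In the chart $x_4=1$, the functions $x_0,x_2,x_3$ are local coordinates on $V_0$ at $o$, and $x_1$ is a unit times $g$. Thus $x_1$ and $x_0$ vanish to orders three and one along the exceptional divisor $G$ over $o$. Moreover, $[x_0:x_2:x_3]$ is a morphism near $S_1$ which extends $\rho$. It follows that on a neighborhood of $\rho^{-1}(E\setminus\{x_0x_2=0\})$ in $V_1$, the function $\xi$ is a unit and
\begin{equation}\label{eq:cone}
\divs(x_1/x_0)=S_1+2G.
\end{equation}

\smallskip\noindent\emph{Step 3: the class vanishes on a smooth model of the conic bundle.}
Let $\Sigma\subset V_0$ consist of the points where two of $x_0,x_1,x_2$ vanish, together with the singular points of the three sections $V_0\cap\{x_j=0\}$, $0\leq j\leq2$. A smooth cubic threefold contains no plane, and its hyperplane sections have isolated singularities. Hence $\dim\Sigma\leq1$. Note that $o,o'\in\Sigma$.

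The scheme $\cC^\circ=\pi^{-1}(V_0\setminus\Sigma)$ is a flat conic bundle with smooth reduced discriminant, so it is smooth and irreducible. Choose a smooth projective compactification $\widetilde\cC$ of $\cC^\circ$ on which $\pi$ extends to a morphism $h:\widetilde\cC\to V_1$. We claim that $h^*\varepsilon=0$.

Write $h^*S_1=\sum_jm_jT_j$ with distinct prime divisors $T_j$. Let $T=\bigcup_jT_j$, and let $N$ be the singular locus of $T$. The class $\varepsilon$ comes from the class in $H^3_{S_1}(V_1)\simeq H^1(S_1)$ given by $\rho^*\beta$. Consider the pullback of this class to $H^3_T(\widetilde\cC)$. Since $N$ has codimension at least two in $\widetilde\cC$, we have $H^3_N(\widetilde\cC)=0$. Therefore the restriction
$$
H^3_T(\widetilde\cC)\longrightarrow H^3_{T\setminus N}(\widetilde\cC\setminus N)\simeq\bigoplus_jH^1(T_j\setminus N)
$$
is injective. The component of our class on $T_j\setminus N$ is $m_j(\rho\circ h)^*\beta$. It vanishes if $m_j$ is even or if $T_j$ maps to a point of $E$.

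Suppose that $m_j$ is odd and that $T_j$ dominates $E$. By Step~2, the function $\xi$ is a unit along $T_j$, and $x_1/x_0$ has odd order there. Normalize $a_1=1$. In the function field of $\widetilde\cC$ we have
$$
a_0^2+\xi a_2^2=-x_1/x_0.
$$
Both terms on the left have even order along $T_j$, so their leading terms cancel. Hence $-\xi$, and so $\xi$, is a square in $\CC(T_j)$. The double cover defined by $\beta$ is therefore trivial over the smooth variety $T_j\setminus N$. This proves the claim.

\smallskip\noindent\emph{Step 4: correspondences.}
We may assume that $\Gamma$ is an integral subvariety. Let $Y\to\Gamma$ be a resolution, and let $h_1,h_2:Y\to V_0$ be the two induced maps. The class in the statement is $h_{1*}h_2^*\varepsilon$. If $h_2(Y)\subset\Sigma$, then $h_2^*\varepsilon=0$ because $H^3(\Sigma)=0$. Otherwise $\Gamma$ meets $V_0\times\cC^\circ$. We may then choose $Y$ so that $h_2$ factors through $\widetilde\cC$, and Step~3 gives $h_2^*\varepsilon=0$.
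\end{proof}

\begin{lemma}\label{lem:conic}
Let $V$ be very general. For every $\Gamma\in\CH_3(V\times\cC_V)$, the integer $m=m((\id\times\pi)_*\Gamma)$ is even.
\end{lemma}

\begin{proof}
The schemes $V\times\cC_V$ form a projective family over the space $B$ of smooth cubics in $\PP^4$. Its relative Hilbert scheme and the finite fiber powers of that scheme have countably many irreducible components. Each is projective over $B$. We may assume that $V$ lies in the image of none of the components which fail to surject onto $B$.

The components of $\Gamma$ then move in flat families over an irreducible variety $B'$ which surjects onto $B$. Choose a smooth connected curve mapping to $B'$ whose image contains the given point and a point over $V_0$. Along this curve, $\Gamma$ deforms to a cycle $\Gamma_0$ on $V_0\times\cC_{V_0}$. The cohomology classes of the pushforwards by $\id\times\pi$ are locally constant. Hence $(\id\times\pi)_*\Gamma_0$ acts on $H^3(V_0,\ZZ)$ as multiplication by $m$. Lemma~\ref{lem:eckardt} gives $m\varepsilon=0$, so $m$ is even.
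\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Suppose that $\delta_V=2z+\pi_*z'$ over $\CC(V)$. Taking closures and using localization, we obtain
$$
[\Delta_V]=2Z_1+(\id\times\pi)_*\Gamma+Z_2\quad\text{in }\CH_3(V\times V),
$$
where $Z_2$ does not dominate the first factor. Apply $m$. The left side gives $1$. The right side gives an even integer, by Lemmas~\ref{lem:divisor} and~\ref{lem:conic}.
\end{proof}

\section{Reference varieties}\label{sec:reference}

\subsection{The equations}
Fix a very general cubic threefold $V$. Let $f\in\CC[x_1,\dots,x_4]$ be its equation in the chart $x_0=1$. The coefficient of $x_4^3$ in $f$ is nonzero. Let $t$ be transcendental over $\CC$, and let $\Omega=\overline{\CC(t)}$.

\begin{construction}\label{constr:reference}
Define polynomials over $\CC(t)$ by
\begin{align*}
F&=uf+x_1x_2(u^2+t^2)+x_1y_1^2+y_2^2+x_2y_3^2,\\
q&=uv-z_1^2-t^2x_2,\\
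c&=f+u(x_1x_2+z_2^2)+2z_1z_2z_3+v(x_1+z_3^2).
\end{align*}
For $4\leq n\leq7$, set $y_i=z_i=0$ whenever $i>n-4$. Let
$$
H_n=\{F=0\}\subset\bA^{n+1},\qquad W_n=\{q=c=0\}\subset\bA^{n+2},\qquad U_n=H_n\setminus\{u=0\}.
$$
The coordinates are $(x,u,y)$ on $H_n$ and $(x,u,v,z)$ on $W_n$.
\end{construction}

\begin{lemma}\label{lem:integral}
The schemes $H_n$ and $W_n$ are geometrically integral of dimension $n$, and $W_n\setminus\{u=0\}\simeq U_n$.
\end{lemma}

\begin{proof}
We work over $\Omega$. For $n=4$, the polynomial $F$ is a primitive quadratic in $u$ with discriminant $(f-2tx_1x_2)(f+2tx_1x_2)$. The two factors are coprime and have odd degree. Their product is not a square, so $F$ is irreducible. Passing from $n$ to $n+1$ replaces $F$ by $\lambda y^2+F$, with a new variable $y$ and $\lambda\in\{1,x_1,x_2\}$. This polynomial is primitive in $y$, and $\lambda F$ is not a square. So it is again irreducible.

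Expanding gives
$$
uc-(x_1+z_3^2)q=uf+x_1x_2(u^2+t^2)+x_1z_1^2+(uz_2+z_1z_3)^2+x_2(tz_3)^2.
$$
Where $u\neq0$, the equation $q=0$ eliminates $v$, and the substitution
$$
(y_1,y_2,y_3)=(z_1,\ uz_2+z_1z_3,\ tz_3)
$$
is invertible. It respects the omission of variables in Construction~\ref{constr:reference}. This gives the isomorphism.

Finally, use $q=0$ to eliminate $x_2$. Then $W_n$ becomes a hypersurface in $\bA^{n+1}$ whose equation contains the monomial $x_4^3$. This equation is not divisible by $u$, and it is prime after inverting $u$. Hence it is irreducible.
\end{proof}

\begin{remark}
Completing the square in $u$ turns $F=0$ into
$$
(2x_1x_2u+f)^2+4x_1x_2(x_1y_1^2+y_2^2+x_2y_3^2)=(f-2tx_1x_2)(f+2tx_1x_2).
$$
This is the shape studied in \cite{CTO}. However, both symbols $(x_1,x_2,f\pm2tx_1x_2)$ ramify along $x_1=0$, so the criterion of that paper does not apply.
\end{remark}

\subsection{A valuation identity}
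The proof that the evaluation map is well defined uses the equation $F$ only through the following lemma. We let $\nu(0)=\infty$.

\begin{lemma}\label{lem:valuation}
Let $M\supset\CC(t)$ be a field with a discrete valuation $\nu$ which is trivial on $\CC$ and satisfies $\nu(t)\geq0$. Let $(x,u,y)\in U_n(M)$. Suppose that the reduction of $[1:x_1:\dots:x_4]$ is nonsplit over the residue field of $\nu$. Then all $x_i$ are integral, and
\begin{equation}\label{eq:valuation}
\nu(u)+\min\{\nu(f),\nu(t)\}=2\min\{\nu(u),\nu(t),\nu(y_1),\nu(y_2),\nu(y_3)\}.
\end{equation}
If $\nu(t)=0$, then $u$ is a unit and all $y_i$ are integral.
\end{lemma}

\begin{proof}
By Remark~\ref{rmk:split}(3), all $x_i$ are integral, $x_1$ and $x_2$ are units, and the reduction of $\langle x_1x_2,x_1,1,x_2\rangle$ is anisotropic. Let $r$ be the minimum on the right side of \eqref{eq:valuation}. Clearly $\nu(ut)\geq2r$. The equation
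$$
-uf=x_1x_2(u^2+t^2)+x_1y_1^2+y_2^2+x_2y_3^2
$$
gives $\nu(uf)\geq2r$. We must show that one of these two inequalities is an equality.

If $\nu(u)=\nu(t)=r$, then $\nu(ut)=2r$. Otherwise at most one of $u$ and $t$ has valuation $r$. Divide the equation by the $2r$-th power of a uniformizer and reduce. The right side becomes the value of the anisotropic form at a nonzero vector. Hence $\nu(uf)=2r$. This proves \eqref{eq:valuation}.

If $\nu(t)=0$, then $r\leq0$, and \eqref{eq:valuation} gives $2r=\nu(u)\geq r$. Thus $r=\nu(u)=0$.
\end{proof}

\subsection{The evaluation map}
Let $\kappa/\CC$ be a field extension. Let $R=\kappa[[\tau]]$ and $L=\kappa((\tau))$. Embed $\CC(t)$ in $L$ by $t\mapsto\tau^e$ for some $e\geq1$.

Consider an $L$-variety with a morphism $x$ to $\PP^4_L$, and a closed point $P$ on it. The field $L(P)$ is complete and discretely valued. Write $R_P$, $\nu_P$ and $\kappa_P$ for its valuation ring, normalized valuation and residue field. Let $\bar x_P\in\PP^4(\kappa_P)$ be the reduction of $x(P)$. Let $f_P\in R_P$ be the value at $x(P)$ of a local equation of $V$ near $\bar x_P$. Define
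$$
\mu(P)=\min\{\nu_P(f_P),\nu_P(t)\},\qquad \ev(P)=\mu(P)\,[\bar x_P]\in A_V(\kappa).
$$
If $\mu(P)>0$, then $\bar x_P$ lies on $V$. If $\mu(P)=0$, we understand $\ev(P)=0$. We apply this to $U_n$ with the morphism $x=[1:x_1:\dots:x_4]$.

\begin{proposition}\label{prop:evaluation}
The rule $P\mapsto\ev(P)$ induces a homomorphism
$$
\ev:\CH_0((U_n)_L)/2\longrightarrow A_V(\kappa).
$$
\end{proposition}

\begin{proof}
Let $C\subset(U_n)_L$ be an integral closed curve, and let $\phi\in L(C)^\times$. Let $\widetilde C$ be the normalization of $C$, and let $\overline C$ be its smooth projective compactification. The morphism $x$ extends to $\overline C$, so $\ev$ is defined on the closed points of $\overline C$.

\smallskip\noindent\emph{Step 1: reduction to the projective curve.}
Let $P\in\widetilde C$ lie over $P'\in C$. The degree $[L(P):L(P')]$ is the product of the ramification index and the residue degree. Hence $\ev(P)=[L(P):L(P')]\ev(P')$.

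Now let $P\in\overline C$ be a closed point with $\bar x_P$ nonsplit. By Remark~\ref{rmk:split}(2), the point $x(P)$ is nonsplit over $L(P)$. Apply Lemma~\ref{lem:valuation} to the valuation $\ord_P$ of $L(C)$, for which $t$ is a unit. The functions $x_i$, $y_i$, $u$ and $u^{-1}$ are all regular at $P$. They generate the coordinate ring of $C$, so $P\in\widetilde C$. By Remark~\ref{rmk:split}(1), $\ev$ therefore vanishes on $\overline C\setminus\widetilde C$. It remains to prove
\begin{equation}\label{eq:reciprocity}
\sum_{P\in\overline C}\ord_P(\phi)\ev(P)=0.
\end{equation}

\smallskip\noindent\emph{Step 2: a regular model.}
By resolution and embedded resolution for excellent surfaces \cite[Sections~8.3 and~9.2]{Liu}, the curve $\overline C$ has a regular projective model $\cS$ over $R$ with the following properties.
\begin{itemize}
\item The map $x$ extends to a morphism $\cS\to\PP^4_R$.
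\item The ideal generated by $t$ and the pullback of the ideal of $V$ is invertible.
\item All components of the special fiber, of $\divs(u)$ and of $\divs(\phi)$ are regular.
\end{itemize}
Let $D=\sum_jd_jD_j$ be the effective divisor defined by this ideal. Its components lie in the special fiber and map to $V_\kappa$.

Call a point $s\in\cS$ split if $x(s)$ is split over the residue field of $s$. Call a prime divisor split if its generic point is split. All points of a regular split prime divisor are split, by Remark~\ref{rmk:split}(2). Along a nonsplit prime divisor, $D+\divs(u)$ has even multiplicity by \eqref{eq:valuation}. Hence
\begin{equation}\label{eq:parity}
D+\divs(u)=2B+B',
\end{equation}
where $B$ is a divisor and $B'$ is a sum of regular split prime divisors.

For a divisor $Z$ on $\cS$, let
$$
\langle Z\rangle=\sum_jd_j\,x_*\bigl(c_1(\cO_\cS(Z))\cap[D_j]\bigr)\in A_V(\kappa).
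$$
This is additive in $Z$ and vanishes on principal divisors. A horizontal component $Z$ of $\divs(\phi)$ is regular and finite over $R$, so it equals $\Spec R_P$ for a closed point $P\in\overline C$. The restriction of $D$ to it has multiplicity $\mu(P)$. Thus $\langle Z\rangle=\ev(P)$. Equation~\eqref{eq:reciprocity} follows once we show that $\langle Z\rangle=0$ for every component $Z$ of the special fiber.

\smallskip\noindent\emph{Step 3: components not contained in $D$.}
Since $t$ vanishes on $Z$, the divisor $D|_Z$ is the pullback of $V$ under $x|_Z$. By the projection formula, $\langle Z\rangle$ is the class of $V\cdot x_*[Z]\in\CH_0(V_\kappa)$. The group $\CH_1(\PP^4_\kappa)$ is generated by a line in $\{x_0=0\}$ which is not contained in $V$. This line meets $V$ in split points. Hence $\langle Z\rangle=0$.

\smallskip\noindent\emph{Step 4: components contained in $D$.}
The intersection cycle of two distinct prime divisors is symmetric in them. Therefore
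$$
\langle Z\rangle=x_*\bigl(c_1(\cO_\cS(D))\cap[Z]\bigr).
$$
If $Z$ is split, then all its points are split, and this class is zero. If $Z$ is nonsplit, then it is not a component of $B'$. By \eqref{eq:parity}, the class $c_1(\cO_\cS(D))\cap[Z]$ agrees modulo two with the zero-cycle $B'|_Z$. That cycle is supported on split points, so again $\langle Z\rangle=0$.
\end{proof}

\begin{theorem}\label{thm:reference}
For $4\leq n\leq7$, the generic-point classes of $(U_n)_\Omega$, $(H_n)_\Omega$ and $(W_n)_\Omega$ are nonzero modulo two.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:integral}, $U_n$ is a dense open subset of both $H_n$ and $W_n$. So it suffices to treat $U_n$. Suppose that its generic-point class vanishes modulo two over $\Omega$. It then vanishes modulo two over a finite extension $K$ of $\CC(t)$. By Puiseux's theorem, there is an embedding $K\subset\CC((\tau))$ with $t=\tau^e$, and we may take $e\geq2$. Let $\kappa=\CC(V)$, so that $K\subset L=\kappa((\tau))$.

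Set $u=\tau$ and $y_1=y_2=y_3=0$. The equation of $U_n$ becomes
$$
f+x_1x_2(\tau+\tau^{2e-1})=0.
$$
The generic point of $V$ is a solution modulo $\tau$, and $\partial f/\partial x_4$ is nonzero there. Hensel's lemma lifts it to a solution in $\kappa[[\tau]]^4$. We obtain a point $P\in U_n(L)$. It is smooth because $\partial F/\partial x_4=u\,\partial f/\partial x_4$ is nonzero at $P$. Lemma~\ref{lem:point} and Proposition~\ref{prop:evaluation} now give $\ev(P)=0$.

On the other hand, $x_1x_2$ has valuation zero at $P$, so $f$ has valuation one. Thus $\mu(P)=1$, and $\ev(P)$ is the image of $\delta_V$ in $A_V(\kappa)$. This contradicts Theorem~\ref{thm:cubic}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The complete intersection has either two distinct equations of degrees at least two and three, or one equation of degree at least four. The variety $W_n$ is cut out by a quadric and a cubic, and $H_n$ by a quartic. By Lemma~\ref{lem:integral} and Theorem~\ref{thm:reference}, Proposition~\ref{prop:transfer} applies to $W_n$ in the first case and to $H_n$ in the second.
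\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
By Theorem~\ref{thm:main}, only intersections of $r$ quadrics remain. For $r\geq4$ and dimension $n\leq6$, they are stably irrational by \cite[Corollary~6.4]{Ott}, which covers $r\geq\max\{4,n-2\}$. For $r\leq2$ they are classically rational. For $r=3$, the variety is birational to a quadric bundle over $\PP^2$ of relative dimension $n-2\geq3$; see \cite{HPT}. This bundle has a rational section by the Tsen--Lang theorem, so it is rational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
Let $n=\dim X$. Since $5\leq n+1\leq a+b$, there are integers $1\leq a'\leq a$ and $4\leq b'\leq b$ with $a'+b'=n+1$. Put $u$ and $a'-1$ of the coordinates $y_i$ of $H_n$ in the first group. Put $x_1,\dots,x_4$ and the other $b'-4$ coordinates $y_i$ in the second. Every monomial of $F$ then has bidegree at most $(2,3)$. Apply Theorem~\ref{thm:reference} and Proposition~\ref{prop:transfer}.
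\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lines}]
Let $Y=\{Q=C=0\}\subset\PP^n$ be a very general intersection of a quadric and a cubic. Its dimension $n-2$ lies between four and seven. The cubic $X_0=\{sQ+C=0\}\subset\PP^{n+1}$, with new coordinate $s$, has a node at $[1:0:\dots:0]$ and no other singular point. Let $\Phi$ be its Fano scheme of lines. The lines through the node form a copy of $Y$ in $\Phi$. Outside $Y$, the scheme $\Phi$ is smooth of the expected dimension $2n-4$, and $\Phi$ is connected \cite[Section~1]{AK}.

\smallskip\noindent\emph{Step 1: the singularities of $\Phi$.}
Near a point of $Y$, a line is spanned by $(1,w)$ and $(0,y)$. Here one fixed coordinate of $y$ equals $1$, and the same coordinate of $w$ equals $0$. Using the multilinear forms of $Q$ and $C$, the equations of $\Phi$ are
$$
C(y)=0,\quad Q(y)+3C(y,y,w)=0,\quad 2Q(y,w)+3C(y,w,w)=0,\quad Q(w)+C(w)=0.
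$$
The first three have independent differentials along $Y$, where $w=0$. They define a smooth variety in which the normal space of $Y$ at $y$ is $y^\perp/y$. The fourth vanishes to order two along $Y$, and its leading term is the nondegenerate form induced by $Q$ on $y^\perp/y$.

Thus $\Phi$ is normal and integral of dimension $2n-4$, and its blow-up $\widetilde\Phi$ along $Y$ is smooth. The fiber over a field-valued point $y\in Y$ is the quadric in $\PP(y^\perp/y)$. Since $Q$ is split, Witt cancellation shows that this quadric has a rational point, so it is rational. By \cite[Proposition~1.8]{CTP}, the morphism $\widetilde\Phi\to\Phi$ induces an isomorphism on $\CH_0$ over every field extension.

\smallskip\noindent\emph{Step 2: the birational type of $\Phi$.}
Two general points $y,y'\in Y$ give two lines through the node. Their plane meets $X_0$ in a third line, which misses the node. The projection of this line to $\PP^n$ meets $\{Q=0\}$ exactly in $y$ and $y'$. We obtain a generically injective rational map $\Sym^2Y\dashrightarrow\Phi$ between varieties of the same dimension. Hence $\widetilde\Phi$ is birational to the Hilbert square $Y^{[2]}$.

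\smallskip\noindent\emph{Step 3: specialization.}
Since $\Phi$ has the expected dimension, it is a flat limit of the variety of lines on a very general cubic. Suppose that the latter admits a decomposition of the diagonal. By Step~1 and the specialization theorem \cite[Th\'eor\`eme~1.14]{CTP}, so does $\widetilde\Phi$. By Step~2, so does $Y^{[2]}$.

Any two $\CC(Y)$-points of $Y^{[2]}$ are then rationally equivalent. Choose distinct complex points $p,p'\in Y$. Compare the pair formed by $p$ and the generic point of $Y$ with the pair $\{p,p'\}$. Applying the universal subscheme as a correspondence gives $\delta_Y+[p]=[p']+[p]$. So $Y$ admits a decomposition of the diagonal, contrary to Theorem~\ref{thm:main}.
\end{proof}

\end{document}
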